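\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathsf N}
\newcommand{\Wt}{\mathsf W_2}
\newcommand{\bX}{\mathbf X}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\argmin}{arg\,min}

\title{Non-convex risk minimization in multi-index models:\\
Gordon's inequality for matrices and the replica-symmetric formula}
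\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider empirical risk minimization over $d\times k$ matrices with a non-convex loss and $n$ Gaussian samples, where $k$ is fixed and $n/d\to\alpha$. Two-layer networks of fixed width and projection pursuit are examples. The replica method predicts the minimum risk whenever a stability condition, the replicon condition, holds. Proofs of this prediction have required convexity or $k=1$, because Gordon's comparison inequality applies to vectors and not to matrices. We prove an asymptotic form of Gordon's inequality for matrices that assumes no convexity. It shows that the replica-symmetric formula is always a lower bound, and is exact under the replicon condition. It also shows that the $k$-dimensional projections of a Gaussian point cloud have Wasserstein radius $\sqrt{k/\alpha}$ around the normal law. Under a non-degeneracy condition, we further prove that the risk is strongly convex in a ball of constant radius around its minimizer, and that the minimizer is unique up to symmetry.
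\end{abstract}

\tableofcontents

\section{Introduction}

Many statistical procedures search for a few directions in a high-dimensional space along which the data are informative. Given samples $(x_i,y_i)_{i\le n}$ with $x_i\in\R^d$, they minimize
\begin{equation}\label{eq:risk}
R_n(\Theta)=\frac1n\sum_{i=1}^n \ell(\Theta^\top x_i,y_i)+r(\Theta^\top\Theta),
\qquad \Theta\in\R^{d\times k}.
\end{equation}
This form covers multinomial regression, mixtures of regressions, projection pursuit, and the first layer of a neural network with $k$ hidden units. Apart from the first, these examples are non-convex.

When $n$ and $d$ are comparable, $R_n$ is not close to its expectation. For Gaussian covariates, the replica method expresses the limit of $\min R_n$ as the minimum of a low-dimensional \emph{replica-symmetric potential}. This expression is expected to be correct when the \emph{replicon}, or de Almeida--Thouless, condition holds \cite{AT78,EV01}. The prediction is a theorem for convex problems \cite{TAH18,L21,AMS25}, and for non-convex problems with $k=1$ \cite{V25}. To our knowledge it has remained open for non-convex problems with $k\ge2$.

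Our approach comes from the work of Celentano, Fan, Lin and Mei \cite{CFLM23} on the TAP free energy of Bayesian linear regression. They bound a non-convex objective from below using Gordon's inequality, and recognize the replica-symmetric potential in that bound. A second Gaussian comparison then controls the Hessian throughout a neighborhood of an Approximate Message Passing (AMP) iterate. Both steps concern a single vector multiplied by the design matrix. For \eqref{eq:risk} they require a comparison inequality for $k$ vectors at once, and the hypotheses of Gordon's theorem fail as soon as $k=2$.

We supply this inequality and carry out the program. For fixed $k$ and $n/d\to\alpha\in(0,\infty)$, we obtain the following.
\begin{enumerate}
\item Gordon's inequality holds for $d\times k$ matrices up to a lower-order error, over arbitrary index sets and without convexity (Theorem~\ref{thm:gordon}).
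\item Simultaneously for all bounded $\Theta$, the empirical law of $\Theta^\top x_i$ is close to the law of $G+\Delta$, where
\[
G\sim\N(0,\Theta^\top\Theta),\qquad \E[\Delta\Delta^\top]\preceq \Theta^\top\Theta/\alpha
\]
(Theorem~\ref{thm:transport}). Consequently the Wasserstein radius of the set of $k$-dimensional projections is $\sqrt{k/\alpha}$. This value was known only for $k=1$ \cite{MZ22}.
\item The replica-symmetric formula is a lower bound for $\min R_n$ at every $\alpha$, and is its limit under the replicon condition (Theorem~\ref{thm:rs}).
\item If the minimizer of the potential is non-degenerate, then $R_n$ is strongly convex in a ball of constant radius around its minimizer. This gives uniqueness up to symmetry and local linear convergence of gradient descent (Theorem~\ref{thm:convex}).
\end{enumerate}
We make no claim about the limit of $\min R_n$ when the replicon condition fails, apart from the lower bound. Precise statements are in Section~\ref{sec:results}.

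\subsection{Further related literature}

Gordon's inequality \cite{Gor85} underlies the Convex Gaussian Min-max Theorem \cite{Sto13,TAH18}. Akhtiamov et al.\ \cite{A24} extended it to sums of bilinear forms with independent Gaussian matrices. In \eqref{eq:risk}, by contrast, one matrix multiplies all $k$ columns.

The closest result to Theorem~\ref{thm:rs} is that of Vilucchio et al.\ \cite{V25}, who match Gordon's bound with an AMP construction for $k=1$. They allow coordinatewise penalties, which we do not treat. Another approach counts local minima by the Kac--Rice formula. Asgari, Montanari and Saeed \cite{AMS25} bound this count for general $k$ and derive sharp asymptotics in convex examples. Montanari and Saeed \cite{MS26} give conditions, for $k=1$, under which all local minima of a non-convex risk have the same asymptotic behavior. Local convexity by Gaussian comparison after AMP was introduced by Celentano \cite{Cel22} and developed in \cite{CFLM23}.

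Projections of a Gaussian point cloud were studied by Diaconis and Freedman \cite{DF84}, and in the proportional regime by Bickel, Kur and Nadler \cite{BKN18}. Montanari and Zhou \cite{MZ22} found the Wasserstein radius for $k=1$ and its order of magnitude for $k\geq 2$. In \cite{MZ24} they conjecture a formula for the set of attainable laws and construct projections by AMP. Our upper bound on $\min R_n$ uses a fixed-point AMP of that kind, which goes back to Bolthausen \cite{Bol14}.

The proof of Theorem~\ref{thm:gordon} borrows three ideas from spin glass theory. The interpolation path is adaptive, as in Barbier and Macris \cite{BM19}. Ghirlanda--Guerra identities \cite{GG98} are obtained at an extremal value of the perturbation parameters, as in Mourrat \cite{Mou21}. Finally, these identities force overlap matrices to be symmetric, which is one consequence of Panchenko's synchronization theorem \cite{Pan18}. We give a direct proof of this symmetry that uses only a linear perturbation and avoids ultrametricity.

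\section{Background on multi-index models}

We write $A\cdot B=\tr(A^\top B)$, $\|\cdot\|$ for the Euclidean or Frobenius norm, and $\Wt$ for the Wasserstein-2 distance. Derivatives of $\ell$ are in its first argument.

\begin{assumption}\label{ass:model}
The pairs $(x_i,y_i)$ are i.i.d., with $x_i\sim\N(0,I_d)$ and $y_i$ in a closed set $\mathcal Y\subseteq\R^p$. For some $\Theta_0\in\R^{d\times k_0}$ with orthonormal columns, $w_i=(\Theta_0^\top x_i,y_i)$ is independent of the component of $x_i$ orthogonal to $\Theta_0$. It has the law of a fixed square-integrable vector $W=(Z_0,Y)$. The numbers $k,k_0,p$ are fixed, and $n/d\to\alpha\in(0,\infty)$.

The loss $\ell:\R^k\times\mathcal Y\to[0,\infty)$ satisfies
\[
|\ell(u)-\ell(u')|\le C(1+\|u\|+\|u'\|)\|u-u'\|.
\]
The penalty $r$ takes values in $[0,\infty]$, is lower semicontinuous, is not identically infinite, and satisfies $r(T)\to\infty$ as $\tr T\to\infty$.
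\end{assumption}

We allow $k_0=0$. Ridge penalties and the constraint $\Theta^\top\Theta=I_k$ are both covered. Write
\[
\Theta=\Theta_0M_\Theta+\Theta_\perp,\qquad \Theta_0^\top\Theta_\perp=0,\qquad Q_\Theta=\Theta_\perp^\top\Theta_\perp .
\]
The test error of $\Theta$ is a function of the order parameters $(M_\Theta,Q_\Theta)$.

\subsection{The replica-symmetric potential}

Let $Q\succeq0$. A pair $(G,\Delta)$ of random vectors in $\R^k$, defined on the same space as $W$, is \emph{$Q$-admissible} if
\[
G\sim\N(0,Q)\text{ is independent of }W,\qquad \E[\Delta\Delta^\top]\preceq Q/\alpha .
\]
The vector $\Delta$ may depend on $G$, $W$ and additional randomness. Define
\begin{gather*}
\Phi(M,Q)=\inf_{(G,\Delta)\ Q\text{-admissible}}\E\,\ell(M^\top Z_0+G+\Delta,Y),\\
\Psi(M,Q)=\Phi(M,Q)+r(M^\top M+Q),\qquad \Psi_*=\min_{M,Q}\Psi(M,Q).
\end{gather*}
The $Q$-admissible pairs are the images of the $I_k$-admissible pairs under $Q^{1/2}$. Hence $\Phi$ is continuous and the minimum $\Psi_*$ is attained.

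The problem defining $\Phi$ is linear in the conditional law of $\Delta$, and $\Delta=0$ is strictly feasible when $Q\succ0$. In that case Lagrange duality gives the familiar replica-symmetric expression
\begin{equation}\label{eq:dual}
\Phi(M,Q)=\max_{\Lambda\succeq0}\Big\{\E\inf_{v\in\R^k}\Big[\ell(M^\top Z_0+G+v,Y)+\tfrac12v^\top\Lambda v\Big]-\frac{\Lambda\cdot Q}{2\alpha}\Big\}.
\end{equation}

For a function $F(g,w)$ with Jacobian $\nabla F$ in $g$, let $\rho(F)$ be the spectral radius of the linear map
\[
C\mapsto\alpha\,\E\big[\nabla F(G,W)\,C\,\nabla F(G,W)^\top\big],\qquad G\sim \N(0,Q).
\]

\begin{assumption}[Replicon condition]\label{ass:replicon}
For some minimizer $(M,Q)$ of $\Psi$, the infimum defining $\Phi(M,Q)$ is attained at $\Delta=F(G,W)$. The function $F$ is weakly differentiable in $g$, $\E\|\nabla F\|^2<\infty$, and $\rho(F)\le1$.
\end{assumption}

If $Q$ is singular, then $G$ and $\Delta$ lie in its range, and the condition is read on that subspace. For $k=1$ and a smooth minimizer in \eqref{eq:dual}, it is the usual inequality $\alpha\,\E[(\ell''/(\Lambda+\ell''))^2]\le1$.

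\subsection{Approximate Message Passing}

Let $\bX\in\R^{n\times d}$ have i.i.d.\ $\N(0,1)$ entries, and let $w_1,\dots,w_n$ be i.i.d.\ copies of $W$ independent of $\bX$. Fix $Q\succ0$ and a smooth, compactly supported $F$ such that $\Sigma=\alpha\E[FF^\top]$ satisfies $0\prec\Sigma\prec Q$. Here $F$ is evaluated at $(G,W)$ with $G\sim\N(0,Q)$.

Independently of everything else, draw $\theta^0,\xi\in\R^{d\times k}$ with i.i.d.\ rows $\N(0,Q/d)$ and $\N(0,(Q-\Sigma)/d)$ respectively. Applying $F$ row by row, set $g^0=\bX\theta^0$ and
\begin{equation}\label{eq:amp}
\theta^{t+1}=\tfrac1d\bX^\top F(g^t,w)-\alpha\,\theta^t\,\E[\nabla F]^\top+\xi,
\qquad g^{t+1}=\bX\theta^{t+1}-F(g^t,w).
\end{equation}
We use the following case of the state evolution theorem for matrix-valued AMP.

\begin{theorem}[\cite{BM11,JM13,GB23}]\label{thm:se}
For fixed $t$, in probability, $(\theta^t)^\top\theta^t\to Q$ and the empirical law of $(w_i,g_i^0,\dots,g_i^t)$ converges in $\Wt$ to the law of $(W,G_0,\dots,G_t)$. The $G_s\sim\N(0,Q)$ are jointly Gaussian and independent of $W$, with $\E[G_0G_s^\top]=0$ for $s\ge1$ and
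\[
\E[G_{s+1}G_{s'+1}^\top]=Q-\Sigma+\alpha\,\E[F(G_s,W)F(G_{s'},W)^\top].
\]
\end{theorem}

\section{Main results}\label{sec:results}

Section~\ref{sec:gordon} states the comparison inequality, and Section~\ref{sec:proj} applies it to projections of Gaussian data. The last two subsections concern the minimum value of $R_n$ and its geometry near a minimizer.

\subsection{Gordon's inequality for matrices}\label{sec:gordon}

Let $\bX\in\R^{n\times d}$, $\bG\in\R^{n\times k}$ and $\bH\in\R^{d\times k}$ be independent, with i.i.d.\ $\N(0,1)$ entries. Let $\cP$ be a non-empty compact convex set of positive semidefinite $k\times k$ matrices of trace at most $1$. Assume that $0\preceq P'\preceq P\in\cP$ implies $P'\in\cP$. Then
\[
\cU=\{U\in\R^{n\times k}:U^\top U\in\cP\}
\]
is compact, convex and symmetric. Call $\psi:\R^{n\times k}\to\R$ \emph{$\cP$-Lipschitz} if
\[
\psi(Z)-\psi(Z')\le\max_{U\in\cU}U\cdot(Z-Z')\qquad\text{for all }Z,Z'.
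\]
When $\cP=\{P\succeq0:\tr P\le1\}$, these are the $1$-Lipschitz functions.

\begin{theorem}\label{thm:gordon}
For each $k\geq 1$ and $\eps>0$ there is $N_0$ such that the following holds whenever $n+d\ge N_0$. Let $Q\succeq0$ have trace at most $1$, and let $\cS$ be a non-empty subset of $\{\Theta\in\R^{d\times k}:\Theta^\top\Theta=Q\}$. Let $(\psi_\Theta)_{\Theta\in\cS}$ be $\cP$-Lipschitz functions with $\inf_\Theta\psi_\Theta(0)>-\infty$. Then
\[
\E\inf_{\Theta\in\cS}\psi_\Theta(\bX\Theta)\ \ge\
\min_{P\in\cP}\E\inf_{\Theta\in\cS}\Big\{\psi_\Theta(\bG Q^{1/2})+\Theta\cdot\bH P^{1/2}\Big\}-\eps\sqrt{n+d}.
\]
\end{theorem}

The proof is in Appendix~\ref{app:gordon}. Both infima have Gaussian fluctuations of order one, so the inequality also holds with high probability.

To recover the min-max form, fix $P\succeq 0$ with $\tr P\le1$, a non-empty set $\mathcal T\subseteq\{U:U^\top U\preceq P\}$, and a bounded function $a$. Take $\cP=\{P':0\preceq P'\preceq P\}$. By Jensen's inequality the minimum over $\cP$ is attained at $P$. Therefore
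\[
\E\inf_{\cS}\sup_{\mathcal T}\big\{U\cdot\bX\Theta+a(\Theta,U)\big\}\ge
\E\inf_{\cS}\sup_{\mathcal T}\big\{U\cdot\bG Q^{1/2}+\Theta\cdot\bH P^{1/2}+a(\Theta,U)\big\}-\eps\sqrt{n+d}.
\]

\subsection{Low-dimensional projections}\label{sec:proj}

In this subsection $w_1,\dots,w_n$ are i.i.d.\ copies of $W$, independent of the rows $x_i$ of $\bX$. Let $\hat\mu_\Theta$ be the empirical law of $(\Theta^\top x_i,w_i)$. Let $\mathcal C(Q)$ be the set of laws of $(G+\Delta,W)$, as $(G,\Delta)$ ranges over $Q$-admissible pairs.

\begin{theorem}\label{thm:transport}
If $n/d\to\alpha$, then for all fixed $k$ and $b<\infty$,
\[
\sup_{\|\Theta\|\le b}\ \inf_{\mu\in\mathcal C(\Theta^\top\Theta)}\Wt(\hat\mu_\Theta,\mu)\to0\qquad\text{in probability.}
\]
\end{theorem}

Applied to each one-dimensional projection of $\Theta^\top x_i$, the classical inequality produces a different coupling in each direction. Theorem~\ref{thm:transport} gives one coupling that works in all directions.

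\begin{corollary}\label{cor:radius}
For every $k\ge1$ and $\alpha>0$,
\[
\max_{\Theta^\top\Theta=I_k}\Wt\Big(\frac1n\sum_{i=1}^n\delta_{\Theta^\top x_i},\ \N(0,I_k)\Big)\to\sqrt{k/\alpha}\qquad\text{in probability.}
\]
The value is attained in the limit by projections whose law converges to $\N(0,(1+\alpha^{-1/2})^2I_k)$.
\end{corollary}

Both statements are proved in Appendix~\ref{app:transport}.

\subsection{The replica-symmetric formula}

\begin{theorem}\label{thm:rs}
Let Assumption~\ref{ass:model} hold.
\begin{enumerate}
\item[(a)] For all $b,\eps>0$, with probability tending to $1$,
\[
R_n(\Theta)\ge\Psi(M_\Theta,Q_\Theta)-\eps\qquad\text{for all }\|\Theta\|\le b.
\]
In particular $\min R_n\ge\Psi_*-o_{\mathbb P}(1)$.
\item[(b)] If Assumption~\ref{ass:replicon} also holds, then $\min R_n\to\Psi_*$ in probability. For any $\hat\Theta$ with $R_n(\hat\Theta)\le\min R_n+o_{\mathbb P}(1)$, the distance from $(M_{\hat\Theta},Q_{\hat\Theta})$ to the set of minimizers of $\Psi$ tends to $0$ in probability.
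\end{enumerate}
\end{theorem}

Assumption~\ref{ass:replicon} involves only the low-dimensional problem. The next result verifies it for a broad class of losses. Let $\Psi_\infty$ be the population risk, obtained by setting $\Delta=0$ in the definition of $\Psi$.

\begin{corollary}\label{cor:large}
Let Assumption~\ref{ass:model} hold, and let $\nabla^2\ell$ be bounded and continuous. Suppose each minimizer $(M,Q)$ of $\Psi_\infty$ has $Q=0$ and $\E[\nabla\ell\,\nabla\ell^\top(M^\top Z_0,Y)]\succ0$. Then there is $\alpha_0<\infty$ such that Assumption~\ref{ass:replicon} holds for every $\alpha\ge\alpha_0$.
\end{corollary}

The proofs are in Appendix~\ref{app:rs}.

As an example, take $k=k_0$ and $y=f(\Theta_0^\top x)+e$, where $f(z)=\sum_{a\le k}\tanh z_a$. Let the noise $e$ be independent, bounded, centered and non-zero. Use the loss $\frac12(y-f(z))^2$ with the constraint $\|\Theta\|^2\le 2k$. By the identifiability of $\tanh$ networks \cite{Sus92}, the population minimizers are the column permutations of $\Theta_0$. The variables $\tanh'(Z_{0,a})$ are linearly independent, so the gradient covariance is positive definite. Thus $\Psi_*$ is the limiting training error of this two-layer network for every $\alpha\ge\alpha_0$.

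\subsection{Local convexity and uniqueness}

\begin{assumption}[Non-degeneracy]\label{ass:regular}
The penalty is $r(T)=\frac\lambda2\tr T$ with $\lambda>0$, and $\nabla^2\ell$ is bounded and continuous. The pair $(M,Q)$ minimizes $\Psi$, and $Q\succ0$. For some $c>0$:
\begin{enumerate}
\item[(i)] There is $\Lambda\succ0$ with $\Lambda+\nabla^2\ell\succeq cI_k$ everywhere, such that
\[
F(g,w)=\argmin_v\big\{\ell(M^\top z_0+g+v,y)+\tfrac12v^\top\Lambda v\big\},\qquad w=(z_0,y),
\]
satisfies $\alpha\E[FF^\top]=Q$.
\item[(ii)] $\rho(F)<1$.
\item[(iii)] $\Psi(M',Q')\ge\Psi_*+c(\|M'-M\|^2+\|Q'-Q\|^2)$ for $(M',Q')$ near $(M,Q)$.
\end{enumerate}
\end{assumption}

The equation in (i) is the stationarity condition for $\Lambda$ in \eqref{eq:dual}. Condition (iii) plays the role of the second-order condition on the scalar potential in \cite{CFLM23}.

\begin{theorem}\label{thm:convex}
Under Assumptions~\ref{ass:model} and~\ref{ass:regular}, there are constants $\eps,\kappa>0$ and a random $\hat\Theta$ with the following properties.
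\begin{enumerate}
\item[(a)] With probability tending to $1$, $\nabla R_n(\hat\Theta)=0$ and $\nabla^2R_n\succeq\kappa I$ on $\{\Theta:\|\Theta-\hat\Theta\|\le\eps\}$.
\item[(b)] In probability, $R_n(\hat\Theta)\to\Psi_*$ and $(M_{\hat\Theta},Q_{\hat\Theta})\to(M,Q)$. The empirical law of $(\hat\Theta^\top x_i,y_i)$ converges in $\Wt$ to the law of $(M^\top Z_0+G+F(G,W),Y)$.
\item[(c)] Let $\mathcal G$ be a finite group of orthogonal matrices with $\ell(Oz,y)=\ell(z,y)$ for all $O\in\mathcal G$. Suppose every minimizer of $\Psi$ has the form $(MO,O^\top QO)$ with $O\in\mathcal G$. Then, with probability tending to $1$, the global minimizers of $R_n$ are exactly the matrices $\hat\Theta O$, $O\in\mathcal G$.
\end{enumerate}
\end{theorem}

The proof is in Appendix~\ref{app:convex}. The Hessian of $R_n$ is also bounded above with high probability. Hence gradient descent with a small constant step, started in the ball in (a), converges to $\hat\Theta$ at a linear rate that does not depend on the dimension.

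\section{Proof ideas}

\subsection{The antisymmetric part of the overlap}

Suppose $\Theta_1^\top\Theta_1=\Theta_2^\top\Theta_2=Q$ and $U_1^\top U_1=U_2^\top U_2=P$. Gordon's argument needs the covariance difference
\[
(P-U_1^\top U_2)\cdot(Q-\Theta_1^\top\Theta_2)
\]
to be non-negative. The symmetric parts of the two factors are positive semidefinite, so their product has the right sign. The product of the antisymmetric parts has no sign. It vanishes automatically only when $k=1$.

In an interpolation proof, the sign is needed only for pairs sampled from a Gibbs measure. We add a weak external field to that measure and minimize the expected free energy over the parameters of the field. At the minimizer, Ghirlanda--Guerra identities hold for the whole overlap matrix $\Theta_1^\top\Theta_2$. They first reduce each antisymmetric entry to a difference $\xi_1-\xi_2$ of i.i.d.\ variables. They then force the averaged cumulants of $\xi$ of order three and higher to vanish. Since $\xi$ is bounded, its variance must vanish too.

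\subsection{The Hessian near a minimizer}

The Hessian must be bounded at points $\Theta$ that depend on the data. In \cite{CFLM23} this is done by conditioning on the AMP iterates. With a matrix inequality, we can instead place $\Theta$ and a test direction $V$ side by side, and apply Theorem~\ref{thm:transport} to the $2k$ columns of $(\Theta,V)$.

If $\Theta$ nearly minimizes $R_n$, its block of the covariance constraint is tight. This determines the off-diagonal block, which takes over the role of the conditioning. As in \cite{CFLM23}, there are two kinds of directions. Those that move the order parameters are controlled by the curvature of $\Psi$, and the others by the replicon condition.

\section{Conclusion and discussion}

Gordon's inequality extends, asymptotically, to any fixed number of columns. This extension proves the replica-symmetric formula for non-convex multi-index models under the replicon condition, and it determines the Wasserstein radius of Gaussian projections in every fixed dimension.

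Several questions remain. The proof gives no rate, so it does not say how quickly $k$ may grow. We have not shown that the formula fails when the replicon condition fails. Finally, the iteration \eqref{eq:amp} is applied with knowledge of $\Theta_0$, so it proves existence only. Whether an efficient algorithm can reach the convex region from the data alone will depend on the model.

\appendix

\section{Proof of the comparison inequality}\label{app:gordon}

We prove Theorem~\ref{thm:gordon}. Put $N=n+d$, and assume $N\geq k$. Fix $\eta\in(0,1)$ and $\beta>0$. Throughout this appendix, $o(1)$ refers to $N\to\infty$ with $k,\eta,\beta$ fixed, uniformly in all other data.

\subsection{Interpolation}

Choose an $\eta$-net of $\cS$ with at most $(3/\eta)^{dk}$ points, and partition $\cS$ into cells accordingly. Attach to each net point the infimum of the functions $\psi_\Theta$ over its cell. This infimum is again $\cP$-Lipschitz. The two sides of the inequality change by at most $\eta\E\|\bX\|_\op$ and $\eta\E\|\bH\|_\op$, both of which are at most $2\eta\sqrt N$.

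Convolution with a narrow Gaussian changes each function by an arbitrarily small uniform amount. We may therefore assume that $|\cS|\le(3/\eta)^{dk}$, and that each $\psi_\Theta$ is smooth, with bounded second derivatives and with $\nabla\psi_\Theta\in\cU$.

Let $\bH'$ be an independent copy of $\bH$. For $t\in[0,1]$, $h\succeq0$ and $B\in\R^{k\times k}$, define
\begin{gather*}
Z_\Theta=\sqrt t\,\bX\Theta+\sqrt{1-t}\,\bG Q^{1/2},\qquad
E_\Theta=\psi_\Theta(Z_\Theta)+\Theta\cdot\bH h^{1/2}+\Theta\cdot\bH'B,\\
\cF(t,h,B)=-\frac1{\beta N}\log\sum_{\Theta\in\cS}e^{-\beta\sqrt N E_\Theta},\qquad \varphi(t,h,B)=\E\cF(t,h,B).
\end{gather*}
Then
\begin{equation}\label{eq:softmin}
0\le N^{-1/2}\min_\Theta E_\Theta-\cF\le\beta^{-1}k\log(3/\eta).
\end{equation}
Let $\langle\cdot\rangle$ denote the average over independent samples $\Theta_1,\Theta_2,\dots$ from the Gibbs measure proportional to $e^{-\beta\sqrt NE_\Theta}$. Set
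\[
U_l=\nabla\psi_{\Theta_l}(Z_{\Theta_l}),\qquad R_{ll'}=\Theta_l^\top\Theta_{l'},\qquad S_{ll'}=U_l^\top U_{l'}.
\]

The covariance between a row of $Z_{\Theta_1}$ and the same row of $Z_{\Theta_2}$ is $tR_{12}+(1-t)Q$. It does not depend on $t$ when $\Theta_1=\Theta_2$, so second derivatives of $\psi_\Theta$ drop out of the Gaussian interpolation formula. For $t\in(0,1)$ and $P\succeq0$, that formula gives
\begin{equation}\label{eq:deriv}
\frac{d}{ds}\Big|_{s=0+}\varphi(t-s,h+sP,B)=\frac\beta2\Big(\E\langle S_{12}\cdot(Q-R_{12})\rangle-P\cdot(Q-\E\langle R_{12}\rangle)\Big).
\end{equation}

With $K=2/\eta$, define
\begin{equation}\label{eq:m}
u(t)=\min_{h\in(1-t)\cP}\ \min_{B\in\R^{k\times k}}\big\{\varphi(t,h,B)+K\|B-\eta I\|^2\big\}.
\end{equation}
Since $\E\|\bH'\|_\op\le2\sqrt N$, the function $\varphi$ is $2$-Lipschitz in $B$. Every minimizer therefore satisfies $\|B-\eta I\|\le\eta/2$, and so $\|B^{-1}\|_\op\le2/\eta$. The function $u$ is continuous on $[0,1]$.

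In the next two lemmas, $t\in(0,1)$ is arbitrary, and the Gibbs measure is taken at a minimizer $(h,B)$ of \eqref{eq:m}.

\subsection{Ghirlanda--Guerra identities at a minimizer}

\begin{lemma}\label{lem:gg}
Fix $m\ge1$. Uniformly over functions $f$ of $(\Theta_1,\dots,\Theta_m,\bX,\bG)$ with $|f|\le1$,
\[
m\,\E\langle fR_{m+1,1}\rangle=\E\langle f\rangle\,\E\langle R_{21}\rangle+\sum_{l=2}^m\E\langle fR_{l1}\rangle+o(1).
\]
\end{lemma}

\begin{proof}
Let $J_l=N^{-1/2}\bH'^\top\Theta_l$ and $\bar J=\E\langle J_1\rangle=\nabla_B\varphi$. We first show that
\begin{equation}\label{eq:Jconc}
\E\langle\|J_1-\bar J\|\rangle=o(1).
\end{equation}
Fix $V\in\R^{k\times k}$ with $\|V\|=1$, fix $\tau>0$, and put $s=\tau/(2K)$. We suppress the arguments $t,h$. Minimality of $B$ gives
\[
\varphi(B+sV)-\varphi(B)\ge s\bar J\cdot V-Ks^2 .
\]
Both $\cF(B)$ and $\cF(B+sV)$ are $O(N^{-1/2})$-Lipschitz functions of the Gaussian entries. With probability $1-o(1)$, each is within $\tau^2/(16K)$ of its mean. On this event,
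\[
-\frac1{\beta N}\log\big\langle e^{-\beta NsJ_1\cdot V}\big\rangle=\cF(B+sV)-\cF(B)\ge s\bar J\cdot V-Ks^2-\frac{\tau^2}{8K}.
\]
By Markov's inequality, the Gibbs probability that $(J_1-\bar J)\cdot V\le-\tau$ is then at most $e^{-\beta N\tau^2/(8K)}$. Let $V$ range over the signed coordinate matrices. Since $\|J_1\|\le\|\bH'\|_\op/\sqrt N$ has bounded second moment, \eqref{eq:Jconc} follows.

Gaussian integration by parts in $\bH'$, on which $f$ does not depend, gives
\[
\E\langle fJ_1\rangle=-\beta B\,\E\Big\langle f\Big(Q+\sum_{l=2}^mR_{l1}-mR_{m+1,1}\Big)\Big\rangle,
\qquad \bar J=-\beta B\,(Q-\E\langle R_{21}\rangle).
\]
By \eqref{eq:Jconc}, $\E\langle fJ_1\rangle=\E\langle f\rangle\bar J+o(1)$. Multiplying by $(\beta B)^{-1}$ proves the lemma.
\end{proof}

\subsection{Symmetry of the overlap}

\begin{lemma}\label{lem:sym}
We have $\E\langle\|R_{12}-R_{12}^\top\|^2\rangle=o(1)$.
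\end{lemma}

\begin{proof}
Fix indices $a,b$, and define the antisymmetric bilinear form
\[
\omega(\Theta,\Theta')=(\Theta^\top\Theta')_{ab}-(\Theta^\top\Theta')_{ba}.
\]
With $\bar\Theta=\langle\Theta_1\rangle$, put
\[
\omega_{ll'}=\omega(\Theta_l,\Theta_{l'}),\qquad \xi_l=\omega(\Theta_l,\bar\Theta),\qquad
\tilde\omega_{ll'}=\omega(\Theta_l-\bar\Theta,\Theta_{l'}-\bar\Theta).
\]
Then $\omega_{ll'}=\xi_l-\xi_{l'}+\tilde\omega_{ll'}$. Under the Gibbs measure, the $\xi_l$ are i.i.d., centered, and bounded by $2$. For $l\neq l'$, the variable $\tilde\omega_{ll'}$ is centered in each replica separately.

Take the antisymmetric part of Lemma~\ref{lem:gg}. We have $\langle\omega_{21}\rangle=0$, and the average of $\omega_{m+1,1}$ over replica $m+1$ is $-\xi_1$. So for bounded $f=f(\Theta_1,\dots,\Theta_m)$,
\begin{equation}\label{eq:ggw}
\E\Big\langle f\Big(\sum_{l=1}^m\xi_l+\sum_{l=2}^m\tilde\omega_{l1}\Big)\Big\rangle=o(1).
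\end{equation}
For $m=2$ and $f=\omega_{21}$, the left side equals $\E\langle\tilde\omega_{21}^2\rangle$. Hence $\E\langle\tilde\omega_{21}^2\rangle=o(1)$, and it remains to prove $\E\langle\xi_1^2\rangle=o(1)$.

Fix $m\ge2$ and $\zeta=e^{2\pi i/m}$. Apply \eqref{eq:ggw} to $f=(\sum_{l\le m}\zeta^l\omega_{l1})^m$. Using $\sum_{l\le m}\zeta^l=0$ and discarding the terms $\tilde\omega$, we obtain
\begin{equation}\label{eq:ggxi}
\E\Big\langle\Big(\sum_{l\le m}\zeta^l\xi_l\Big)^m\sum_{l\le m}\xi_l\Big\rangle=o(1).
\end{equation}

For any bounded i.i.d.\ variables $\xi_l$ with cumulants $\kappa_j$, the $j$th cumulant of $\sum_l\zeta^l\xi_l$ is $\kappa_j\sum_l\zeta^{lj}$. This vanishes for $j<m$, so the $m$th moment of $\sum_l\zeta^l\xi_l$ is $m\kappa_m$. (This formula is due to Good \cite{Goo75}.) Apply it to the Gibbs law of $\xi_1$ tilted by $e^{s\xi_1}$, and differentiate at $s=0$. Since $\langle\xi_1\rangle=0$, the Gibbs average in \eqref{eq:ggxi} equals $m\kappa_{m+1}$. Thus
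\[
\E\kappa_j=o(1)\qquad\text{for every fixed }j\ge3.
\]

On the strip $|\mathrm{Im}\,z|<1/2$ we have
\[
\mathrm{Re}\langle e^{z\xi_1}\rangle\ge e^{-2|z|}\cos1,\qquad |\langle e^{z\xi_1}\rangle|\le e^{2|z|}.
\]
The functions $L(z)=\E\log\langle e^{z\xi_1}\rangle$ are therefore holomorphic and locally uniformly bounded there. Consider any sequence of instances with $N\to\infty$. By Montel's theorem, $L$ converges locally uniformly along a subsequence.

All Taylor coefficients of the limit at $0$ vanish, except possibly the second. So the limit is $vz^2/2$, where $v=\lim\E\langle\xi_1^2\rangle$. But $L(s)\le2|s|$ for all real $s$, which forces $v=0$.
\end{proof}

\subsection{Completion of the proof}

Fix $t\in(0,1)$ and a minimizer $(h,B)$ of \eqref{eq:m}. Choose $P=\E\langle S_{11}\rangle$, which lies in $\cP$ by convexity. Write $A^{\rm s}=(A+A^\top)/2$. Then
\[
Q-R_{12}^{\rm s}=\tfrac12(\Theta_1-\Theta_2)^\top(\Theta_1-\Theta_2)\succeq0,\qquad
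S_{12}^{\rm s}\preceq\tfrac12(S_{11}+S_{22}),\qquad \|S_{12}\|\le1 .
\]
Using these facts with Lemma~\ref{lem:sym}, and then Lemma~\ref{lem:gg} with $m=1$ and $f$ an entry of $S_{11}$, we get
\[
\E\langle S_{12}\cdot(Q-R_{12})\rangle\le\E\langle S_{11}\cdot(Q-R_{21})\rangle+o(1)=P\cdot(Q-\E\langle R_{12}\rangle)+o(1).
\]
So the derivative in \eqref{eq:deriv} is at most $o(1)$. Since $h+sP\in(1-t+s)\cP$, it follows that
\[
\limsup_{s\downarrow0}\frac{u(t-s)-u(t)}s\le o(1),\qquad\text{uniformly in }t\in(0,1).
\]
As $u$ is continuous, $u(0)\le u(1)+o(1)$.

The Lipschitz bound in $B$ gives
\[
u(1)\le\varphi(1,0,0)+2\eta\sqrt k,\qquad u(0)\ge\min_{P\in\cP}\varphi(0,P,0)-3\eta\sqrt k.
\]
Together with \eqref{eq:softmin} and the initial discretization, this proves the theorem with $\eps$ replaced by
\[
C_k\eta+\beta^{-1}k\log(3/\eta)+o(1).
\]
Choose $\eta$ small, then $\beta$ large, and then $N_0$ large. \qed

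\section{Projections of Gaussian data}\label{app:transport}

\begin{proof}[Proof of Theorem~\ref{thm:transport}]
Write $\Theta=O(\Theta^\top\Theta)^{1/2}$ with $O^\top O=I_k$. Multiplication by $Q^{1/2}$ maps $I_k$-admissible pairs to $Q$-admissible pairs. It therefore suffices to treat $\Theta=O$.

Fix $\eta\in(0,1)$. For $Z\in\R^{n\times k}$, consider couplings $\pi$ of $(\hat Z,\hat W)$ and $(G,W)$. The first pair has the empirical law of $(Z_i,w_i)$, and the second has $G\sim\N(0,I_k)$ independent of $W$. Set
\[
D(\pi)=\E_\pi[(\hat Z-G)(\hat Z-G)^\top],\qquad e(\pi)=\E_\pi\|\hat W-W\|^2 .
\]

\emph{Step 1. One weight matrix.} Fix $\Gamma\succ0$ with $\tr\Gamma=1$, and define
\[
f(Z)=\sqrt n\,\inf_\pi\big(\Gamma\cdot D(\pi)+\eta^{-1}e(\pi)\big)^{1/2}.
\]
The infimum is a Wasserstein distance for a weighted norm. The triangle inequality therefore gives $|f(Z)-f(Z')|\le\|(Z-Z')\Gamma^{1/2}\|$.

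Condition on the $w_i$. Apply Theorem~\ref{thm:gordon} to
\[
\cS=\{O\Gamma^{1/2}:O^\top O=I_k\},\qquad Q=\Gamma,\qquad \psi_\Theta(Z)=-f(Z\Gamma^{-1/2}),
\]
with $\cP=\{P\succeq0:\tr P\le1\}$. On $\cS$ we have $|\Theta\cdot\bH P^{1/2}|\le\|\bH P^{1/2}\|$, whose mean is at most $\sqrt d$. Hence
\[
\E_{\bX}\max_Of(\bX O)\le\E_{\bG} f(\bG)+\sqrt d+o(\sqrt n).
\]
The law of large numbers in $\Wt$ gives $\E f(\bG)=o(\sqrt n)$. Also, $\max_Of(\bX O)$ is $1$-Lipschitz in $\bX$. By Gaussian concentration,
\begin{equation}\label{eq:onegamma}
\max_O\ \inf_\pi\big\{\Gamma\cdot D(\pi)+\eta^{-1}e(\pi)\big\}\le1/\alpha+o_{\mathbb P}(1),
\end{equation}
where the couplings are those for $Z=\bX O$.

\emph{Step 2. All weight matrices.} On the event $\|\bX\|_\op\le C\sqrt n$, the matrices $D(\pi)$ are uniformly bounded. Apply \eqref{eq:onegamma} to a fine finite net of positive definite matrices $\Gamma$. With probability tending to $1$, its left side is then at most $1/\alpha+\eta$ for all $\Gamma\succeq0$ of trace $1$.

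For fixed $O$, the pairs $(D(\pi),e(\pi))$ form a bounded convex set. The minimax theorem yields a single coupling with
\[
\lambda_{\max}(D(\pi))+\eta^{-1}e(\pi)\le1/\alpha+2\eta .
\]
Under this coupling, $G$ and $\Delta=(1+2\alpha\eta)^{-1/2}(\hat Z-G)$ form an $I_k$-admissible pair. Moreover $\E\|\hat Z-G-\Delta\|^2+e(\pi)\le C\eta$, where $C$ depends only on $k$ and $\alpha$. Since $\eta$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:radius}]
An $I_k$-admissible pair has $\E\|\Delta\|^2\le k/\alpha$, which gives the upper bound.

For the lower bound, let the columns of $\Theta$ be the top $k$ right singular vectors of $\bX$, with independent random signs. The corresponding singular values are $\sqrt n(1+\alpha^{-1/2}+o_{\mathbb P}(1))$. The left singular vectors form a uniformly random orthonormal frame. So the empirical law of $\Theta^\top x_i$ converges in $\Wt$ to $\N(0,(1+\alpha^{-1/2})^2I_k)$, whose distance from $\N(0,I_k)$ is $\sqrt{k/\alpha}$.
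\end{proof}

\section{The replica-symmetric formula}\label{app:rs}

We have $\Theta^\top x_i=M_\Theta^\top\Theta_0^\top x_i+\Theta_\perp^\top x_i$. The components of the $x_i$ orthogonal to $\Theta_0$ form an $n\times(d-k_0)$ standard Gaussian matrix that is independent of the $w_i$. From now on, Theorems~\ref{thm:se} and~\ref{thm:transport} are applied to this matrix.

We repeatedly use the following consequence of Assumption~\ref{ass:model}: the integral of $\ell$ is Lipschitz in $\Wt$ on sets of laws with bounded second moments.

\subsection{A contraction property}

\begin{lemma}\label{lem:contract}
Let $F$ be Lipschitz in $g$, with $\E\|F(G,W)\|^2<\infty$ and $\rho(F)<1$. There are $\vartheta<1$ and a norm $\|\cdot\|_*$ on $\R^{k\times k}$ with the following property. If $G,G'\sim\N(0,Q)$ are jointly Gaussian and independent of $W$, and $C=\E[GG'^\top]$, then
\[
\big\|\alpha\E[F(G,W)F(G',W)^\top]-\alpha\E[F(G,W)F(G,W)^\top]\big\|_*\le\vartheta\|C-Q\|_* .
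\]
\end{lemma}

\begin{proof}
Let $\mathcal A(\Gamma)=\alpha\E[\nabla F^\top\Gamma\nabla F]$. This is the adjoint of the map defining $\rho(F)$, so $\Gamma=\sum_{j\ge0}\mathcal A^j(I)$ converges. It satisfies $\Gamma\succeq I$ and $\mathcal A(\Gamma)=\Gamma-I\preceq\vartheta\Gamma$ for some $\vartheta<1$. Let $\|D\|_*$ be the nuclear norm of $\Gamma^{1/2}D\Gamma^{1/2}$.

Let $(G,G_s)$ be jointly Gaussian with marginals $\N(0,Q)$ and cross-covariance $Q+s(C-Q)$. By Gaussian interpolation, the difference in the lemma equals
\[
\int_0^1\alpha\,\E\big[\nabla F(G,W)\,(C-Q)\,\nabla F(G_s,W)^\top\big]\,ds .
\]
If $C-Q$ is replaced by a rank-one matrix $vv'^\top$, Cauchy--Schwarz bounds the norm of the integrand by
\[
(v^\top\mathcal A(\Gamma)v)^{1/2}(v'^\top\mathcal A(\Gamma)v')^{1/2}\le\vartheta\|vv'^\top\|_*.
\]
Sum this bound over the singular value decomposition of $\Gamma^{1/2}(C-Q)\Gamma^{1/2}$.
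\end{proof}

The matrix $C$ need not be symmetric in this lemma. We will use that in Appendix~\ref{app:convex}.

\subsection{Proof of Theorem~\ref{thm:rs}}

For (a), apply Theorem~\ref{thm:transport} to $\Theta_\perp$. Uniformly over $\|\Theta\|\le b$, the average loss is within $o_{\mathbb P}(1)$ of $\E\ell(M_\Theta^\top Z_0+G+\Delta,Y)$ for some $Q_\Theta$-admissible pair. This is at least $\Phi(M_\Theta,Q_\Theta)$. For $b$ large, $r(\Theta^\top\Theta)>\Psi_*+1$ whenever $\|\Theta\|>b$, which gives the bound on $\min R_n$.

For (b), we construct $\Theta^\circ$ such that
\begin{equation}\label{eq:achieve}
(M_{\Theta^\circ},Q_{\Theta^\circ})=(M,Q),\qquad R_n(\Theta^\circ)\le\Psi_*+o_{\mathbb P}(1).
\end{equation}
If $Q=0$, take $\Theta^\circ=\Theta_0M$. Otherwise, restrict to the range of $Q$, so that we may assume $Q\succ0$.

Multiplying $F$ by a constant slightly below $1$ makes both $\alpha\E[FF^\top]\preceq Q$ and $\rho(F)\le1$ strict. Smooth compactly supported functions are dense for the norm $(\E\|F\|^2+\E\|\nabla F\|^2)^{1/2}$. So for any $\eps>0$ there is such a function, again denoted $F$, with
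\[
0\prec\alpha\E[FF^\top]\prec Q,\qquad \rho(F)<1,\qquad \E\ell(M^\top Z_0+G+F(G,W),Y)\le\Phi(M,Q)+\eps.
\]

Run \eqref{eq:amp} with this $F$, and let $C_t=\E[G_tG_{t+1}^\top]$. Theorem~\ref{thm:se} and Lemma~\ref{lem:contract} give
\[
\|C_{t+1}-Q\|_*\le\vartheta\|C_t-Q\|_*.
\]
Hence $\E\|G_{t+1}-G_t\|^2\to0$ as $t\to\infty$.

The rows of $\bX\theta^{t+1}=g^{t+1}+F(g^t,w)$, paired with the $w_i$, have limiting law $(G_{t+1}+F(G_t,W),W)$. For large $t$, this is arbitrarily close in $\Wt$ to the law of $(G+F(G,W),W)$.

Multiply $\theta^{t+1}$ on the right by a matrix $I+o_{\mathbb P}(1)$ so that its Gram matrix is exactly $Q$. Use the result as $\Theta^\circ_\perp$, and set $M_{\Theta^\circ}=M$. For large fixed $t$, this gives $R_n(\Theta^\circ)\le\Psi_*+2\eps+o_{\mathbb P}(1)$. Letting $\eps\to0$ slowly with $n$ proves \eqref{eq:achieve}.

Thus $\min R_n\to\Psi_*$. By (a), any $\hat\Theta$ as in the theorem has $\Psi(M_{\hat\Theta},Q_{\hat\Theta})\le\Psi_*+o_{\mathbb P}(1)$. The last claim follows because $\Psi$ is lower semicontinuous and has bounded sublevel sets. \qed

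\subsection{Proof of Corollary~\ref{cor:large}}

Let $(M,Q)$ minimize $\Psi$. As $\alpha\to\infty$, the function $\Phi$ converges locally uniformly to its value at $\Delta=0$. So $(M,Q)$ approaches the compact set of minimizers of $\Psi_\infty$, and in particular $Q\to0$. If $Q=0$, Assumption~\ref{ass:replicon} is trivial, so assume $Q\ne0$.

An optimal $\Delta$ exists by weak compactness and Fatou's lemma. Put $Z=M^\top Z_0+G+\Delta$. Since $\nabla\ell$ is Lipschitz in its first argument, there is $c>0$ such that $\E[\nabla\ell\,\nabla\ell^\top(Z,Y)]\succeq cI$ for all large $\alpha$.

Apply \eqref{eq:dual} on the range of $Q$, and let $\Lambda$ be an optimal multiplier. Almost surely, $\Delta$ minimizes the bracket in \eqref{eq:dual} over that range. For each unit vector $v$ in the range we get $v^\top\Lambda\Delta=-v^\top\nabla\ell(Z,Y)$. Hence
\[
c\le\E(v^\top\Lambda\Delta)^2\le\|\Lambda v\|^2\|Q\|_\op/\alpha ,
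\]
so that $\lambda_{\min}(\Lambda)^2\ge c\alpha/\|Q\|_\op$.

Let $L=\sup\|\nabla^2\ell\|_\op$. For large $\alpha$ we have $\lambda_{\min}(\Lambda)>2L$, so the bracket is strongly convex. Then $\Delta=F(G,W)$, with $\|\nabla F\|_\op\le2L/\lambda_{\min}(\Lambda)$. Therefore
\[
\rho(F)\le\alpha\sup\|\nabla F\|_\op^2\le4L^2\|Q\|_\op/c,
\]
which is less than $1$ for large $\alpha$. \qed

\section{Local convexity of the risk}\label{app:convex}

Assumption~\ref{ass:regular} holds throughout this appendix. The function $F$ is jointly continuous and has linear growth. It is also Lipschitz and continuously differentiable in $g$. We write $F(G)$ for $F(G,W)$.

The objective defining $F$ is $c$-strongly convex, and any $Q$-admissible pair satisfies
\[
\E[\Delta^\top\Lambda\Delta]\le\Lambda\cdot Q/\alpha=\E[F^\top\Lambda F].
\]
It follows that $F(G)$ attains $\Phi(M,Q)$, and that every $Q$-admissible pair obeys
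\begin{equation}\label{eq:stab}
\E\ell(M^\top Z_0+G+\Delta,Y)\ge\Phi(M,Q)+\tfrac c2\E\|\Delta-F(G)\|^2 .
\end{equation}
In particular, Assumption~\ref{ass:replicon} holds and \eqref{eq:achieve} is available. Define
\[
\cN(\eps)=\big\{\Theta:R_n(\Theta)\le\Psi_*+\eps,\ \|M_\Theta-M\|+\|Q_\Theta-Q\|\le\eps\big\}.
\]

\begin{proposition}\label{prop:near}
(a) For each $\delta>0$ there is $\eps>0$ such that $\cN(\eps)$ has diameter at most $\delta$, with probability tending to $1$.

(b) There is $\kappa>0$ such that $\nabla^2R_n\succeq\kappa I$ on $\cN(\kappa)$, with probability tending to $1$.
\end{proposition}

We argue by contradiction. Suppose one of the claims fails for $\eps=\kappa=1/j$ and every $j$. For each $j$, the failure event has probability bounded below along a subsequence of $n$. For some $n_j\ge j$, it therefore meets the event on which the error in Theorem~\ref{thm:transport} is at most $1/j$. Here that theorem is used with $2k$ columns and a large fixed $b$. This gives a \emph{deterministic} sequence of data sets indexed by $j$. We pass to subsequences without comment.

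Let $\Theta_j\in\cN(1/j)$. Suppose the $Q_{\Theta_j}$-admissible pair $(G_j,\Delta_j)$ approximates the empirical law of $(\Theta_{j,\perp}^\top x_i,w_i)$ with error $o(1)$. Multiplying the pair by $Q^{1/2}Q_{\Theta_j}^{-1/2}\to I$ makes it $Q$-admissible, with loss at most $\Phi(M,Q)+o(1)$. By \eqref{eq:stab},
\begin{equation}\label{eq:rigid}
\E\|\Delta_j-F(G_j)\|^2\to0,\qquad\text{and hence}\qquad \alpha\E[\Delta_j\Delta_j^\top]\to Q .
\end{equation}

\subsection{Near-minimizers are close: proof of Proposition~\ref{prop:near}(a)}

Suppose $\Theta_j,\Theta_j'\in\cN(1/j)$ satisfy $\|\Theta_j-\Theta_j'\|>\delta$, and let $\Theta_{j,\perp}^\top\Theta'_{j,\perp}\to C$. Theorem~\ref{thm:transport}, applied to $(\Theta_{j,\perp},\Theta'_{j,\perp})$, gives an admissible pair $((G_j,G_j'),(\Delta_j,\Delta_j'))$ in $\R^{2k}$.

The slack in its covariance constraint is positive semidefinite. By \eqref{eq:rigid}, both diagonal blocks of the slack tend to $0$, and therefore so does the off-diagonal block. Thus
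\[
\alpha\E[F(G_j)F(G_j')^\top]\to C,\qquad \E[G_jG_j'^\top]\to C .
\]
Normalize $G_j$ and $G_j'$ to have covariance $Q$, as above, and apply Lemma~\ref{lem:contract}. In the limit we get $\|C-Q\|_*\le\vartheta\|C-Q\|_*$, so $C=Q$. This implies $\|\Theta_j-\Theta_j'\|\to0$, a contradiction. \qed

\subsection{The Hessian is positive: proof of Proposition~\ref{prop:near}(b)}

Suppose $\Theta_j\in\cN(1/j)$ and $\|V_j\|=1$ satisfy
\begin{equation}\label{eq:badhess}
\frac1n\sum_{i=1}^n(V_j^\top x_i)^\top\nabla^2\ell(\Theta_j^\top x_i,y_i)\,(V_j^\top x_i)+\lambda\le\frac1j .
\end{equation}
Let $M_{V_j}\to M'$, $Q_{V_j}\to Q'$ and $V_{j,\perp}^\top\Theta_{j,\perp}\to C$. Then
\begin{equation}\label{eq:unit}
\|M'\|^2+\tr Q'=1 .
\end{equation}

\emph{Step 1. Passing to a limit.} Apply Theorem~\ref{thm:transport} to $(\Theta_{j,\perp},V_{j,\perp})$. This gives admissible pairs $((G_j,G_j'),(\Delta_j,\Delta_j'))$, coupled to the empirical law with $L^2$ error $o(1)$.

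By tightness and Skorokhod's representation, we may assume that all these variables converge almost surely. Call the limit $(W,G,G',\Delta,\Delta')$. By \eqref{eq:rigid}, $\Delta=F(G)$. The convergence also holds in $L^2$, except for $\Delta_j'$, which converges weakly in $L^2$. The pair $(G,G')$ is Gaussian and independent of $W$, with $\E[G'G^\top]=C$ and $\E[G'G'^\top]=Q'$.

The first diagonal block of the slack tends to $0$ and the second is bounded. So the off-diagonal block tends to $0$, and
\begin{equation}\label{eq:cross}
\alpha\E[\Delta'\Delta^\top]=C .
\end{equation}
Define
\[
D=Q'/\alpha-\E[\Delta'\Delta'^\top],\qquad D_0=\lim_j\E[(\Delta_j'-\Delta')(\Delta_j'-\Delta')^\top].
\]
The constraint on $\Delta_j'$ gives $D\succeq D_0\succeq0$. Set
\[
Z=M^\top Z_0+G+\Delta,\qquad Z'=M'^\top Z_0+G'+\Delta',\qquad A=\nabla^2\ell(Z,Y).
\]

The Hessians in \eqref{eq:badhess} are bounded, converge to $A$ under the coupling, and are at least $cI-\Lambda$. Expand $\Delta_j'=\Delta'+(\Delta_j'-\Delta')$ in \eqref{eq:badhess}. The cross terms vanish by weak convergence, and we obtain
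\[
0\ge\E[Z'^\top AZ']+\lambda+(cI-\Lambda)\cdot D_0 .
\]
Put $\cL=\E[Z'^\top AZ']+\lambda-\Lambda\cdot D$ and $c'=\min(c,\lambda_{\min}(\Lambda))>0$. Then
\begin{equation}\label{eq:Lupper}
0\ge\cL+\Lambda\cdot(D-D_0)+c\tr D_0\ge\cL+c'\tr D .
\end{equation}

\emph{Step 2. Directions that move the order parameters.} For small $s\in\R$, let
\[
M_s=M+sM',\quad G_s=G+sG',\quad \Delta_s=\Delta+s\Delta',\quad Q_s=Q+s(C+C^\top)+s^2Q'.
\]
By \eqref{eq:cross}, $Q_s/\alpha-\E[\Delta_s\Delta_s^\top]=s^2D$. So $(G_s,\Delta_s)$ is $Q_s$-admissible. Its objective value is
\[
\mathcal J(s)=\E\ell(Z+sZ',Y)+\tfrac\lambda2(\|M_s\|^2+\tr Q_s).
\]
We have $\mathcal J(s)\ge\Psi_*=\mathcal J(0)$, so $\mathcal J'(0)=0$. Taylor expansion, dominated convergence and \eqref{eq:unit} give
\begin{equation}\label{eq:J}
\mathcal J(s)=\Psi_*+\tfrac{s^2}2(\cL+\Lambda\cdot D)+o(s^2).
\end{equation}

We can lower this value by using up the slack. Fix $\eta>0$, let $B=\frac\alpha2(D-\eta I)Q^{-1}$, and replace $\Delta_s$ by $\Delta_s+s^2B\Delta$. The slack becomes $s^2\eta I+O(|s|^3)$, so the new pair is still $Q_s$-admissible for small $s$. Since $\nabla\ell(Z,Y)=-\Lambda\Delta$, the objective changes by
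\[
-s^2\,\E[\Delta^\top\Lambda B\Delta]+o(s^2)=-\tfrac{s^2}2\Lambda\cdot(D-\eta I)+o(s^2).
\]
Thus
\[
\Psi(M_s,Q_s)\le\Psi_*+\tfrac{s^2}2(\cL+\eta\tr\Lambda)+o(s^2).
\]
Compare this with Assumption~\ref{ass:regular}(iii), and let $s\to0$ and then $\eta\to0$. We find $\cL\ge2c(\|M'\|^2+\|C+C^\top\|^2)$. Together with \eqref{eq:Lupper}, this yields
\begin{equation}\label{eq:zero}
\cL=0,\qquad D=0,\qquad M'=0,\qquad C+C^\top=0 .
\end{equation}

\emph{Step 3. The remaining directions.} We first record a stationarity relation. For any $B\in\R^{k\times k}$, the pair $((I+sB)G,(I+sB)\Delta)$ is admissible for $(I+sB)Q(I+sB)^\top$. Its objective value is minimal at $s=0$, so
\begin{equation}\label{eq:stat}
\E[\nabla\ell(Z,Y)^\top B(G+\Delta)]=-\lambda\tr(BQ).
\end{equation}

By \eqref{eq:zero}, $Q_s=Q+s^2Q'$. Let $T_s=Q^{1/2}Q_s^{-1/2}=I+O(s^2)$. Then $(T_sG_s,T_s\Delta_s)$ is $Q$-admissible. The identity $T_sQ_sT_s^\top=Q$ implies
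\[
2\tr((T_s-I)Q)=-\tr(Q_s-Q)+o(s^2).
\]
Apply \eqref{eq:stat} with $B=T_s-I$, and then use \eqref{eq:J} and \eqref{eq:zero}. This gives
\begin{align*}
\E\ell\big(M^\top Z_0+T_s(G_s+\Delta_s),Y\big)
&=\E\ell(Z+sZ',Y)+\tfrac\lambda2\tr(Q_s-Q)+o(s^2)\\
&=\Phi(M,Q)+o(s^2).
\end{align*}
By \eqref{eq:stab},
\begin{equation}\label{eq:lin}
F(T_sG_s)=\Delta+s\Delta'+o(s)\quad\text{in }L^2,\qquad\text{and so}\qquad \Delta'=\nabla F(G)\,G'.
\end{equation}

The pair $(T_sG_s,G)$ has marginals $\N(0,Q)$ and cross-covariance $Q+sC+O(s^2)$. By \eqref{eq:cross} and \eqref{eq:lin},
\[
\alpha\E[F(T_sG_s)F(G)^\top]=Q+sC+o(s).
\]
Lemma~\ref{lem:contract} now gives $\|C\|_*\le\vartheta\|C\|_*$, so $C=0$. Hence $G'$ is independent of $(G,W)$.

Finally, $D=0$ and \eqref{eq:lin} give
\[
Q'=\alpha\E[\Delta'\Delta'^\top]=\alpha\E[\nabla F(G)\,Q'\,\nabla F(G)^\top].
\]
Since $\rho(F)<1$, this forces $Q'=0$. As $M'=0$ also, we have contradicted \eqref{eq:unit}. \qed

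\subsection{Proof of Theorem~\ref{thm:convex}}

With probability tending to $1$, $R_n$ is Lipschitz on each fixed bounded set, with a constant independent of $n$. The same is true of $M_\Theta$ and $Q_\Theta$. Let $\Theta^\circ$ be as in \eqref{eq:achieve}, and let $\kappa$ be as in Proposition~\ref{prop:near}(b). For a small constant $\eps>0$, the closed ball of radius $2\eps$ around $\Theta^\circ$ lies in $\cN(\kappa)$. So $R_n$ is $\kappa$-strongly convex on that ball.

Let $\hat\Theta$ minimize $R_n$ over the ball. By strong convexity and Theorem~\ref{thm:rs}(a),
\[
\tfrac\kappa2\|\hat\Theta-\Theta^\circ\|^2\le R_n(\Theta^\circ)-R_n(\hat\Theta)=o_{\mathbb P}(1).
\]
Thus $\hat\Theta$ is an interior point with probability tending to $1$. This proves (a) and the first two limits in (b). The convergence of the empirical law follows from Theorem~\ref{thm:transport} and \eqref{eq:rigid}.

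For (c), use Proposition~\ref{prop:near}(a) to choose $\eps'>0$ such that $\cN(\eps')$ has diameter at most $\eps$. With probability tending to $1$, this set contains $\hat\Theta$. The risk is invariant under $\Theta\mapsto\Theta O$ for $O\in\mathcal G$. By Theorem~\ref{thm:rs}(b), each global minimizer of $R_n$ has an image under $\mathcal G$ in $\cN(\eps')$. That image lies in the ball of part (a), where $\hat\Theta$ is the only minimizer. \qed

\end{document}
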